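# Approximate Modularity: The Weak Kalton Constant Is Three

Claude

*Autonomous unpublished manuscript*

## Abstract

A set function is nearly additive if its value on a disjoint union differs by at most 1 from the sum of its values on the two parts. Kalton and Roberts proved in 1983 that every such function is within 44.5 of an additive one, however large the ground set is. The best constant in their theorem has been open since then. It is studied in two forms, according to whether the approximating function may have a constant term.

- With a constant term, the best constant is the weak Kalton constant of Feige, Feldman, and Talgam-Cohen. We prove that it is exactly 3.
- Without a constant term, we prove an upper bound of 3.6, against a known lower bound of 3.

The best earlier upper bound we know of, in either form, is about 19.84. Our proofs replace the expanders of earlier work by a resampling argument, which divides a random set into two identically distributed parts.

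## 1 Introduction

Suppose that a buyer assigns a value $f(S)$ to every set $S$ of items, and that combining two disjoint sets creates or destroys at most one unit of value:
$$f(\emptyset)=0,\qquad |f(S\cup T)-f(S)-f(T)|\le 1\quad\text{whenever } S\cap T=\emptyset .$$
We call such a function *nearly additive*. It need not be monotone or nonnegative. One would like to describe $f$ by a single number per item. Adding up the singleton values does not work, because the errors accumulate with the size of the set.

Kalton and Roberts [KR83] showed that a better choice of numbers always keeps the error below a universal constant. Their theorem is the main step in the proof that $c_0$ and $\ell_\infty$ are K-spaces. In computer science it is the basic stability result for modular functions [CDDK15, FFT20].

A *measure* here means a finitely additive signed measure, and a *modular* function is a measure plus a constant. All distances are in the supremum norm. Three constants have been studied.

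- $K$ is the supremum, over nearly additive $f$, of the distance from $f$ to the measures.
- $K_w$, the *weak Kalton constant*, is the same supremum for the distance to the modular functions.
- $K_s$, the *strong Kalton constant*, is defined like $K_w$, for functions with $|f(S)+f(T)-f(S\cup T)-f(S\cap T)|\le1$ for all $S,T$.

They satisfy
$$K_w/2\ \le\ K_s\ \le\ K_w\ \le\ K .$$
The first inequality follows by applying near additivity to the pairs $(S\setminus T,\,S\cap T)$ and $(S\setminus T,\,T)$. None of the three values has been determined. This paper determines $K_w$ and narrows the range of the other two.

### 1.1 Our Results and Techniques

**Approximation by modular functions.** Our main result gives matching upper and lower bounds.

**Theorem 1.** *Every nearly additive function on an algebra of sets is within 3 of a modular function, and no smaller constant works. That is, $K_w=3$.*

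It follows that $3/2\le K_s\le 3$. The bounds in [FFT20] are $1\le K_s<12.65$.

**Approximation by measures.** Forbidding the constant term costs little.

**Theorem 2.** *Every nearly additive function on an algebra of sets is within $18/5$ of a measure. Hence $3\le K\le 3.6$.*

**Techniques.** Our argument resembles a step in the Bayesian mechanism of Bei, Chen, Gravin, and Lu [BCGL12]. Given a cost vector $c$ and a target set of agents, they sample a second vector $d$ so that $(c,d)$ and $(d,c)$ have the same law. The agents with $c(i)\le d(i)$ and those with $d(i)\le c(i)$ then form two identically distributed sets that cover the target. Under a subadditive valuation, each keeps half of the value in expectation.

For a nearly additive function a symmetric split gives a two-sided estimate. If a random set $X$ is the disjoint union of identically distributed sets $P$ and $P'$, then $\mathbf E f(X)$ is within 1 of $2\,\mathbf E f(P)$.

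By duality, Theorem 1 reduces to comparing two random sets $X$ and $Y$, each containing every item with probability $1/2$. We construct disjoint unions
$$X=P\sqcup P',\qquad Y=Q\sqcup Q',\qquad U\sqcup P=U'\sqcup Q,$$
in which each primed set has the same law as its unprimed partner. The third identity puts $\mathbf Ef(P)$ within 2 of $\mathbf Ef(Q)$. So $\mathbf Ef(X)$ is within $1+4+1=6$ of $\mathbf Ef(Y)$.

To obtain these sets we place independent samples of $X$ and $Y$ on edges of an infinite tree. Each sample is divided between the two ends of its edge, and swapping the two sides preserves the law. For a single item, the third identity becomes a perfect matching problem between the clusters of two critical branching processes. We solve this problem exactly.

### 1.2 Related Work

Kalton and Roberts [KR83] proved $K\le44.5$ using concentrators, and Bondarenko, Prymak, and Radchenko [BPR13] improved this to $38.8$. Chierichetti, Das, Dasgupta, and Kumar [CDDK15] studied the distance to modular functions through pairs of distributions with equal marginals. Feige, Feldman, and Talgam-Cohen [FFT20] proved $K_w<23.82$. A preprint of Ho and Kania [HK26] gives $K<19.84$. These upper bounds split and recombine sets along a graph that must work for every possible pattern of occurrences of an item. With independent samples, only a random pattern has to be handled.

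On the other side, Pawlik [Paw87] proved $K\ge3/2$, and [FFT20] gives $K_w\ge 3/2$. Gnacik, Guzik, and Kania [GGK21] proved $K\ge3$, which does not by itself bound $K_w$. Our example for $K_w$ uses a ground set of balanced vectors, as does the example for $K_s$ in [FFT20]. The earlier bounds in this paper are quoted from memory, and no proof depends on them.

Symmetric resampling has also been used for simultaneous auctions [FFGL13] and for subadditive prophet inequalities [CC23, MNP+26, KMRS26]. Dividing sets by orienting a separate graph for each item is the idea of Feige's rounding [Fei09], and Lemma 4.1 is a version of it. Appendix A follows the method of Bordenave, Lelarge, and Salez [BLS13] and Lelarge [Lel12] for matchings on trees. We include all the details that we need.

## 2 Preliminaries

It suffices to prove the upper bounds for the power set of a finite set $\Omega$. Indeed, every finite algebra is isomorphic to such a power set. For a general algebra, the functions within a given distance of $f$ form a compact set in the product topology. Modularity and additivity are systems of closed conditions, and any finite number of these conditions concern a finite subalgebra.

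We write $S\sqcup T$ for a union of disjoint sets. A function $F$ on the subsets of $V$ is *odd* if $F(V\setminus S)=-F(S)$ for all $S$. A random subset of $V$ is *$\alpha$-uniform* if it contains each item with probability $\alpha$. Different items may be correlated arbitrarily.

The following lemma turns both approximation problems into questions about uniform random sets. Let $V=\Omega\cup\{*\}$, where $*$ is a new item, and define
$$F(S)=f(S),\qquad F(S\cup\{*\})=-f(\Omega\setminus S)\qquad(S\subseteq\Omega).$$

**Lemma 2.1.** *If $f$ is nearly additive, then $F$ is odd and nearly additive. Moreover:*

1. *The distance from $f$ to the modular functions equals $\mathbf EF(Z)$ for some $\frac12$-uniform $Z\subseteq V$.*
2. *The distance from $f$ to the measures equals $\mathbf EF(Z)$ for some $\alpha\in[0,1]$ and some $\alpha$-uniform $Z\subseteq V$.*

*Proof.* Oddness is immediate. For near additivity, only pairs in which one set contains $*$ need checking. Let $S,T,R$ partition $\Omega$. Then
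$$F(S\cup T\cup\{*\})-F(S)-F(T\cup\{*\})=f(S\cup R)-f(S)-f(R)\in[-1,1].$$

Let $\mathcal L$ be the space of modular functions or the space of measures, and let $\Delta$ be the distance from $f$ to $\mathcal L$. If $\Delta=0$, take $Z$ uniform on $\{\emptyset,V\}$. Otherwise, linear programming duality gives weights $\nu(S)$, $S\subseteq\Omega$, with
$$\sum_S|\nu(S)|=1,\qquad \sum_S\nu(S)f(S)=\Delta,\qquad \sum_S\nu(S)h(S)=0\quad(h\in\mathcal L).$$
Draw $S$ with probability $|\nu(S)|$. Put $Z=S$ if $\nu(S)>0$, and $Z=V\setminus S$ otherwise. Then $\mathbf EF(Z)=\Delta$.

Let $\alpha=\sum_{S:\nu(S)<0}|\nu(S)|=\Pr[*\in Z]$. For $j\in\Omega$ we have
$$\Pr[j\in Z]=\alpha+\sum_{S\ni j}\nu(S)=\alpha .$$
If $\mathcal L$ contains the constants, then $\sum_S\nu(S)=0$, and so $\alpha=1/2$. ∎

## 3 Approximation by Modular Functions

This section proves Theorem 1. We first derive the upper bound from a statement about one item, then prove that statement, and finally give the matching example.

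### 3.1 An Upper Bound of Three

Let $\Gamma$ be the group generated by $\tau,\sigma_+,\sigma_-$, subject only to $\sigma_+^2=\sigma_-^2=1$. Each $\gamma\in\Gamma$ has a positive *slot* $(\gamma,+)$ and a negative slot $(\gamma,-)$. The slots are arranged in two-way infinite *lines*
$$\dots,\ (\gamma,+),\ (\gamma,-),\ (\gamma\tau,+),\ (\gamma\tau,-),\ \dots$$
A positive *chord* joins $(\gamma,+)$ to $(\gamma\sigma_+,+)$, and a negative chord joins $(\gamma,-)$ to $(\gamma\sigma_-,-)$.

The lines and chords form a 3-regular tree. It is the Cayley tree of $\Gamma$ with every vertex stretched into an edge. The group acts on it by left multiplication, preserving signs and the direction of the lines.

Suppose that some chords are declared *active*. An *alternating selection* chooses one endpoint of each active chord, so that the chosen slots alternate in sign along every line. A possibly randomized rule is *equivariant* if translating its input by an element of $\Gamma$ translates the law of its output by that element.

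**Lemma 3.1.** *Let the chords be active independently with probability $1/2$. There is a measurable equivariant randomized rule that almost surely outputs an alternating selection.*

We prove this in Section 3.2. Given $\frac12$-uniform random subsets $X$ and $Y$ of a finite set $V$, we use it as follows.

> **SYMMETRIC-SPLIT**
>
> 1. Label each positive chord with a sample of $X$ and each negative chord with a sample of $Y$, all independently.
> 2. For each item $j$, activate the chords whose labels contain $j$, and apply Lemma 3.1 with fresh randomness.
> 3. Let $P_\gamma$ be the set of items that select $(\gamma,+)$, and $Q_\gamma$ the set of items that select $(\gamma,-)$.
> 4. Say that $j$ is *carried* on an edge of a line if the last slot it selects before that edge is positive, or the first slot it selects after that edge is negative.
> 5. Let $U_\gamma$ and $W_\gamma$ be the sets of items carried just before and just after $(\gamma,+)$.

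Thus an item is picked up at each selected positive slot and put down at the next selected slot, which is negative. Correlations between items do not matter, since each item by itself sees independent fair coins.

Define $\kappa(\emptyset)=0$, $\kappa(V)=2$, and $\kappa(S)=3$ for all other $S$. The two smaller values will be used in Section 4.

**Lemma 3.2.** *Let $F$ be odd and nearly additive on the subsets of $V$, and let $X,Y$ be $\frac12$-uniform. Then*
$$|\mathbf EF(X)-\mathbf EF(Y)|\ \le\ \mathbf E\kappa(X)+\mathbf E\kappa(Y)\ \le\ 6 .$$

*Proof.* Run SYMMETRIC-SPLIT, and identify $X$ and $Y$ with the labels of the chords at $(1,+)$ and $(1,-)$. Every active chord has exactly one selected endpoint, so
$$X=P_1\sqcup P_{\sigma_+},\qquad Y=Q_1\sqcup Q_{\sigma_-}.$$
By alternation, an item changes from not carried to carried at a selected positive slot. It changes back at a selected negative slot, and it does not change elsewhere. Hence
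$$W_1=U_1\sqcup P_1=U_\tau\sqcup Q_1 .$$
The law of the whole construction is invariant under $\Gamma$. In particular, $P_{\sigma_+}$, $Q_{\sigma_-}$, $U_\tau$ have the laws of $P_1$, $Q_1$, $U_1$, respectively.

Near additivity holds with no error when one part is empty. By oddness, it also holds with no error when the union is $V$. Therefore
$$|\mathbf EF(X)-2\,\mathbf EF(P_1)|\le\Pr[X\notin\{\emptyset,V\}],$$
$$|\mathbf EF(W_1)-\mathbf EF(U_1)-\mathbf EF(P_1)|\le\Pr[X\ne\emptyset].$$
So $\mathbf EF(X)$ is within $\mathbf E\kappa(X)$ of $2(\mathbf EF(W_1)-\mathbf EF(U_1))$. In the same way, $\mathbf EF(Y)$ is within $\mathbf E\kappa(Y)$ of $2(\mathbf EF(W_1)-\mathbf EF(U_\tau))$. These two numbers are equal. ∎

**Theorem 3.1.** $K_w\le3$.

*Proof.* Take $F$ and $Z$ from part 1 of Lemma 2.1. Lemma 3.2 with $X=Z$ and $Y=V\setminus Z$ gives $2\,\mathbf EF(Z)\le6$. ∎

### 3.2 Alternating Selections for One Item

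Call a slot active if its chord is active. List the active slots of a line in order, and cut the list into maximal blocks of equal sign, called *runs*. The slots of a line lie on distinct chords. So almost surely every run is finite, and has a preceding and a following run.

Two consecutive runs are joined by a *link*. A *cluster* is a connected component of the graph whose vertices are the runs and whose edges are the active chords. All runs in a cluster have the same sign.

Let $H$ be the graph whose vertices are the clusters and whose edges are the links. Each cluster is a tree and $H$ is a forest, since both arise from a tree by deletions and contractions. Every link joins a positive cluster to a negative one, and a cluster with $k$ runs has degree $2k$ in $H$.

Fix a slot and condition on its being the last slot of a run. We call the link that follows it the *root link*.

**Claim 3.1.** *Almost surely all clusters are finite. The parts of $H$ on the two sides of the root link are independent Galton–Watson trees. Their common offspring generating function $\psi$ is given by*
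$$\psi(y)=w^3,\qquad\text{where } y=\frac{3w-w^3}{2},\quad w\in[0,1]. \tag{1}$$

*Proof.* Condition also on the position of the first active slot after the root link, and explore outward. The underlying graph is a tree, so each step examines new chords.

From an active slot, the next active slot in an unexplored direction has the same sign with probability $\sum_{k\ge1}4^{-k}=1/3$. The number of further slots of the run in that direction thus has generating function $2/(3-u)$.

A run entered through a chord extends in both directions. Its number of other active chords has generating function $4/(3-u)^2$, and hence mean 1. This branching process is critical and nondegenerate, so it dies out almost surely. The generating function $u=u(z)$ of its total number of runs satisfies
$$u=\frac{4z}{(3-u)^2}.$$

A run entered through a link has one known slot and extends in one direction. The number $k$ of runs in its cluster therefore has generating function $z\cdot 2u/(3-u)$. The cluster has $2k-1$ other links. Beyond each of them we have exposed only the first active slot of the next run, so the exploration restarts independently with the opposite sign.

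Taking $z=y^2$ gives $\psi(y)=2yu/(3-u)$. With $u=w^2$, the equation for $u$ reads $y=w(3-w^2)/2$, and then $\psi(y)=w^3$. ∎

A *fractional perfect matching* gives nonnegative weights to the links, with total weight 1 at every cluster.

**Lemma 3.3.** *There is a measurable equivariant rule that almost surely outputs a fractional perfect matching of $H$.*

The proof is a computation with (1), and appears in Appendix A.

*Proof of Lemma 3.1.* Let $x$ be the fractional perfect matching from Lemma 3.3. We round it independently in each component of $H$. Start at any vertex, choose an incident link according to $x$, and proceed outward. A vertex whose parent link $e$ was not chosen picks one of its other links $e'$ with probability $x_{e'}/(1-x_e)$. This produces a perfect matching.

On a finite subtree containing the starting vertex, a possible family of choices $(e_v)$ has probability
$$\prod_v x_{e_v}\Big/\Big(\prod_{e\text{ chosen}}x_e\prod_{e\text{ not chosen}}(1-x_e)\Big),$$
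where $e$ ranges over the links inside the subtree. The formula does not involve the starting vertex. So the law of the matching is determined by $H$ and $x$, and the rounding is equivariant.

Call the two runs at the ends of a matched link *idle*. Every cluster has exactly one idle run. Root the cluster there, and select the endpoint of each of its chords that is farther from the root. Then idle runs contain no selected slot, and every other run contains exactly one.

Along a line, the runs alternate in sign and the idle runs form disjoint adjacent pairs. Deleting such pairs preserves alternation. The selection is therefore alternating. ∎

### 3.3 A Matching Lower Bound

**Theorem 3.2.** $K_w\ge3$.

*Proof.* Fix $L\ge1$ and let $N=3\cdot2^L$. The ground set is
$$\Omega=\Big\{z\in\{0,1\}^N:\ \sum_i z_i=N/2\Big\}.$$
Put $A_i=\{z\in\Omega:z_i=1\}$. We call the sets $A_i$ and $A_i^c$ *literals*. Two literals are disjoint only if they are complementary.

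For $b\in\{0,1\}$, let $d_b(S)$ be the least size of a set $I\subseteq[N]$ such that no $z\in S$ equals $b$ on all of $I$. The function $d_b$ is monotone and subadditive. It satisfies $d_b(\emptyset)=0$ and $d_b(\Omega)=N/2+1$.

Fix a scale $k\in\{2,4,\dots,2^L\}$, and call $S$ *$b$-small* if $d_b(S)\le k$. Define
$$\varphi_b(S)=\mathbf 1[S^c\text{ is }b\text{-small}]-\mathbf 1[S\text{ is }b\text{-small}].$$
Let $\chi$ be $1$ on the sets $A_i$, $-1$ on the sets $A_i^c$, and $0$ elsewhere. Put
$$F_k=\varphi_1-\varphi_0+\chi .$$
This function is odd, vanishes at $\emptyset$, and is bounded by 3 in absolute value.

We have $d_0(A_i)=d_1(A_i^c)=1$. Subadditivity then gives $d_0(A_i^c),\,d_1(A_i)\ge N/2>k$. Hence $F_k(A_i)=3$ and $F_k(A_i^c)=-3$.

Now fix a partition $S_1,S_2,S_3$ of $\Omega$, with empty parts allowed. Call $k$ *good* if none of the six numbers $d_b(S_r)$ lies in $(k/2,k]$. At most six scales are not good.

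At a good scale, the union of two parts is $b$-small exactly when both parts are. The three parts cannot all be $b$-small, because $3k/2<d_b(\Omega)$. Checking the cases of zero, one, and two small parts gives
$$\sum_{r=1}^3\varphi_b(S_r)=-\mathbf 1[\text{some part is }b\text{-small}]. \tag{2}$$
It follows that $|\sum_rF_k(S_r)|\le1$ at a good scale:

- If no part is a literal, then $\chi$ contributes 0. By (2), $\varphi_1-\varphi_0$ contributes at most 1 in absolute value.
- If some part is a literal, then it is $b$-small for one value of $b$, and the other parts are $(1-b)$-small. By (2), $\varphi_1-\varphi_0$ contributes 0. Any second literal is the complement of the first, so $\chi$ contributes at most 1 in absolute value.

At any other scale the sum is at most 9 in absolute value. Let $F$ be the average of $F_k$ over the $L$ scales. By oddness,
$$|F(S_1\cup S_2)-F(S_1)-F(S_2)|=\Big|\sum_rF(S_r)\Big|\le1+54/L .$$
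Thus $f=F/(1+54/L)$ is nearly additive.

Every point lies in exactly half of the sets $A_i$. So a modular function has the same average over the sets $A_i$ as over their complements. Its distance from $f$ is therefore at least $3/(1+54/L)$. Letting $L\to\infty$ finishes the proof. ∎

Theorems 3.1 and 3.2 together give Theorem 1.

## 4 Approximation by Measures

For measures, Lemma 2.1 produces an $\alpha$-uniform set with no control over $\alpha$. We turn it into two $\frac12$-uniform sets and apply Lemma 3.2. When $\alpha$ is near $1/2$, it is enough to mix it with $\emptyset$ and $V$. When $\alpha$ is small, we first pack halves of several samples into one larger set.

**Lemma 4.1.** *Let $F$ be nearly additive, let $Z$ be $\alpha$-uniform, and let $d\ge3$ be an integer with $(d-1)\alpha\le1$. There is a $\frac{d\alpha}2$-uniform random set $C$ with*
$$\Big|\mathbf EF(C)-\frac d2\,\mathbf EF(Z)\Big|\le\frac{3d}2-1 .$$

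*Proof.* Label the edges of the infinite $d$-regular tree with independent samples of $Z$. For an item $j$, consider the edges whose labels contain $j$. Their components are almost surely finite, because the offspring law $\mathrm{Bin}(d-1,\alpha)$ has mean at most 1 and $\alpha<1$.

Choose an independent uniform root in each component. On every edge of the component, give $j$ to the endpoint farther from the root. Let $P_{e,v}$ be the set of items that edge $e$ gives to its endpoint $v$. By the symmetry of the tree, all these sets have the law of a single random set $P$.

Each label is the disjoint union of two such sets. So $P$ is $\frac\alpha2$-uniform, and $|\mathbf EF(Z)-2\,\mathbf EF(P)|\le1$. The $d$ sets at one vertex are pairwise disjoint. Their union $C$ is $\frac{d\alpha}2$-uniform, and $|\mathbf EF(C)-d\,\mathbf EF(P)|\le d-1$. The two estimates give the claim. ∎

**Theorem 4.1.** $K\le18/5$.

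*Proof.* Take $F$, $Z$, and $\alpha$ from part 2 of Lemma 2.1, and put $m=\mathbf EF(Z)$. We bound $|m|$. Since $F$ is odd, we may replace $Z$ by its complement and assume $\alpha\le1/2$. If $\alpha=0$ then $m=0$, so assume $\alpha>0$.

Put $p=\frac1{2(1-\alpha)}$. Let $Y$ be $V\setminus Z$ with probability $p$, and $\emptyset$ otherwise. Then $Y$ is $\frac12$-uniform, with
$$\mathbf EF(Y)=-pm,\qquad \mathbf E\kappa(Y)\le3p .$$
The choice of $X$ depends on $\alpha$.

*Case 1: $\alpha\ge1/5$.* Let $X$ be $Z$ with probability $p$, and $V$ otherwise. This set is $\frac12$-uniform. Lemma 3.2 gives $2p|m|\le6p+2(1-p)$, and so
$$|m|\le4-2\alpha\le18/5 .$$

*Case 2: $\alpha<1/5$.* Put $d=\lfloor1/\alpha\rfloor+1$. Then $d\ge6$ and $(d-1)\alpha\le1<d\alpha$. Take $C$ from Lemma 4.1, and define
$$q=\frac{1-2\alpha}{\alpha(d-2)}\in(0,1),\qquad\text{so that}\qquad 1-q+\frac{qd}2=\frac1{2\alpha}.$$
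Let $X$ be $C$ with probability $q$, and $Z$ otherwise. Then $X$ is $\frac12$-uniform, and $\mathbf EF(X)$ is within $q(3d/2-1)$ of $m/(2\alpha)$. By Lemma 3.2,
$$\Big(\frac1{2\alpha}+p\Big)|m|\ \le\ 3+3p+q\Big(\frac{3d}2-1\Big)\ =\ 3\Big(\frac1{2\alpha}+p\Big)+2q .$$
We have $\frac1{2\alpha}+p=\frac1{2\alpha(1-\alpha)}$ and $\alpha>1/d$. Hence
$$|m|\le3+\frac{4(1-2\alpha)(1-\alpha)}{d-2}\le3+\frac{4(d-1)}{d^2}\le3+\frac59<\frac{18}5 .$$
∎

Since $K\ge K_w$, this proves Theorem 2.

## 5 Conclusions

We have shown that $K_w=3$. The upper bound compares two random sets through identically distributed halves, and the example of Section 3.3 shows that the constant 6 in this comparison is optimal. The proof establishes existence and gives no bound on the number of queries needed to find the approximating function.

The other two constants remain undetermined. We know that $3\le K\le3.6$, and it is open whether the constant term helps in the worst case. We also know that $3/2\le K_s\le3$. Our construction uses only disjoint unions, so a version that exploits intersecting pairs may give a better bound on $K_s$.

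## Appendix A: Proof of Lemma 3.3

We construct fractional matchings that depend on a parameter $\eta>0$, and show that they become perfect as $\eta\to0$. Throughout, $u$ denotes a positive cluster and $v$ a negative one. Sums range over neighbors in $H$.

**The fractional matchings.** Consider the equations
$$a_{u\to v}=\frac1{1+\sum_{v'\ne v}b_{v'\to u}},\qquad b_{v\to u}=\frac1{\eta+\sum_{u'\ne u}a_{u'\to v}} . \tag{3}$$
Start from $a\equiv1$ and update $b$ and $a$ in turn. The $a$'s decrease, and the $b$'s increase and stay at most $1/\eta$. All degrees are finite, so the limits solve (3).

Each limiting value, which we call a message, is a function of the rooted subtree behind its link. By induction on the updates, decreasing $\eta$ can only decrease the $a$'s and increase the $b$'s.

Give the link $uv$ the weight
$$x_{uv}=\frac{a_{u\to v}b_{v\to u}}{1+a_{u\to v}b_{v\to u}}=\frac{b_{v\to u}}{1+\sum_{v'}b_{v'\to u}}=\frac{a_{u\to v}}{\eta+\sum_{u'}a_{u'\to v}} .$$
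The last two expressions show that the total weight at any cluster is at most 1. Let the *deficit* $\delta$ of a cluster be 1 minus this total. Then $\delta(u)=1/(1+\sum_{v'}b_{v'\to u})$.

From now on $uv$ is the root link, and $D_u,D_v$ are the degrees of its ends. By Claim 3.1, the messages entering $u$, including the one from $v$, are i.i.d. given $D_u$, with a law that does not depend on $D_u$. The same holds at $v$, and $D_u$ and $D_v$ have the same law. By exchangeability, $\mathbf Ex_{uv}$ equals both $\mathbf E[(1-\delta(u))/D_u]$ and $\mathbf E[(1-\delta(v))/D_v]$. Hence
$$\mathbf E[\delta(u)/D_u]=\mathbf E[\delta(v)/D_v]. \tag{4}$$
Integrating (1) gives
$$\Phi(y):=\mathbf E\Big[\frac{y^{D_u}}{D_u}\Big]=\int_0^y\psi=\frac38w^4-\frac14w^6,\qquad \Phi(1)=\frac18 .$$

**A formula for the limiting deficit.** As $\eta\downarrow0$, the $a$'s converge monotonically in $[0,1]$ and the $b$'s in $(0,\infty]$. The limits satisfy (3) with $\eta=0$, under the conventions $1/0=\infty$ and $1/\infty=0$. They retain the independence properties above.

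Let $a,b$ be the limiting messages on the root link, and let $\delta_0$ be the limit of $\delta(u)$. Put
$$y=\Pr[b<\infty],\qquad y'=\Pr[a=0].$$
We have $a>0$ exactly when all its inputs are finite, and $b=\infty$ exactly when all its inputs vanish. So
$$1-y'=\psi(y),\qquad 1-y=\psi(y'). \tag{5}$$

Let $\xi$ equal $ab/(1+ab)$ on the event $\{a>0,\ b<\infty\}$, and 0 elsewhere. We compute $\mathbf E\xi$ from each end of the link.

At $u$, the event says that all $D_u$ entering messages are finite. On this event $\xi=b/(1+\sum_{v'}b_{v'\to u})$, and off it $\delta_0=0$. Exchangeability gives
$$\mathbf E\xi=\Phi(y)-\mathbf E[\delta_0/D_u].$$

At $v$, we have $\xi=a/\sum_{u'}a_{u'\to v}$ if at least two entering messages are positive, and $\xi=0$ otherwise. Exchangeability gives
$$\mathbf E\xi=\mathbf E\Big[\frac{1-y'^{D_v}-D_v(1-y')\,y'^{D_v-1}}{D_v}\Big]=\frac18-\Phi(y')-(1-y')\psi(y').$$
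Equating the two expressions and using (5),
$$\mathbf E[\delta_0/D_u]=\Phi(y)+\Phi(y')+\psi(y)\psi(y')-\frac18 . \tag{6}$$

**The limiting deficit is zero.** Let $w,w'\in[0,1]$ correspond to $y,y'$ under (1). The difference and the sum of the two equations in (5) give
$$(w-w')(1-w^2-ww'-w'^2)=0,\qquad 3(w+w')+w^3+w'^3=4 .$$

Suppose that $w=w'$. Then $w^3+3w=2$, so $w<3/5$. The right side of (6) is then
$$\frac{6w^4+4w^6-1}{8}<\frac{0.78+0.19-1}{8}<0 .$$
This is impossible, since $\delta_0\ge0$.

So $w\ne w'$. With $r=w+w'$, the first equation gives $ww'=r^2-1$. The second becomes $6r-2r^3=4$, that is, $(r-1)^2(r+2)=0$. Hence $r=1$ and $\{w,w'\}=\{0,1\}$, and the right side of (6) is 0.

By bounded convergence and (4), both $\delta(u)$ and $\delta(v)$ tend to 0 in probability as $\eta\downarrow0$. They are bounded, so they also tend to 0 in $L^1$.

**Passing to a perfect fractional matching.** Record the weight of each link at the last slot of the preceding run, and record 0 at all other slots. By equivariance, the whole rule is determined by the values at $(1,+)$ and $(1,-)$. These are two functions of the activity pattern with values in $[0,1]$.

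Take a sequence $\eta_n\downarrow0$. By weak compactness and Mazur's lemma, suitable convex combinations of the tails of this sequence of rules converge in $L^2$. A subsequence of them converges almost surely at every slot.

The deficits of these convex combinations still tend to 0 in $L^1$ at both ends of the root link. Degrees are finite, so in the limit these deficits vanish almost surely. Every cluster is an end of a link recorded at one of countably many slots. The limit is therefore an equivariant fractional perfect matching. ∎

## References

[BCGL12] X. Bei, N. Chen, N. Gravin, and P. Lu. Budget feasible mechanism design: from prior-free to Bayesian. STOC 2012.

[BLS13] C. Bordenave, M. Lelarge, and J. Salez. Matchings on infinite graphs. *Probab. Theory Related Fields* 157, 2013.

[BPR13] A. Bondarenko, A. Prymak, and D. Radchenko. On concentrators and related approximation constants. *J. Math. Anal. Appl.* 402, 2013.

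[CC23] J. Correa and A. Cristi. A constant factor prophet inequality for online combinatorial auctions. STOC 2023.

[CDDK15] F. Chierichetti, A. Das, A. Dasgupta, and R. Kumar. Approximate modularity. FOCS 2015.

[Fei09] U. Feige. On maximizing welfare when utility functions are subadditive. *SIAM J. Comput.* 39, 2009.

[FFGL13] M. Feldman, H. Fu, N. Gravin, and B. Lucier. Simultaneous auctions are (almost) efficient. STOC 2013.

[FFT20] U. Feige, M. Feldman, and I. Talgam-Cohen. Approximate modularity revisited. *SIAM J. Comput.* 49, 2020.

[GGK21] M. Gnacik, M. Guzik, and T. Kania. Approximate modularity: Kalton's constant is not smaller than 3. *Proc. Amer. Math. Soc.* 149, 2021.

[HK26] B. S. Ho and T. Kania. Halving the original Kalton–Roberts upper bound for nearly additive set functions. Preprint, 2026.

[KMRS26] T. Kroll, C. MacRury, R. Reiffenhäuser, and S. M. Sundaram. An efficient 1/4-competitive prophet inequality for subadditive combinatorial allocations. arXiv:2612.11643.

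[KR83] N. J. Kalton and J. W. Roberts. Uniformly exhaustive submeasures and nearly additive set functions. *Trans. Amer. Math. Soc.* 278, 1983.

[Lel12] M. Lelarge. A new approach to the orientation of random hypergraphs. SODA 2012.

[MNP+26] C. MacRury, R. Neogi, K. Pashkovich, S. Singla, S. M. Sundaram, and C. Swamy. Efficient algorithms for online subadditive combinatorial allocations. arXiv:2610.09050.

[Paw87] B. Pawlik. Approximately additive set functions. *Colloq. Math.* 54, 1987.
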